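\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{exam}{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\di}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ut}{\widetilde u}
\newcommand{\ft}{\widetilde f}

\begin{document}
\title[Boundary Rigidity without Convexity]{Boundary Rigidity without Convexity in Sub-Riemannian Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The distances between nearby boundary points of a Riemannian manifold need not determine the metric inside when the boundary is flat or concave. We prove that for a large class of smooth sub-Riemannian manifolds no convexity is needed. The distances on an arbitrarily small non-characteristic piece of the boundary determine both the distribution and the metric nearby. The class contains every metric on every fat distribution of corank at least two and rank at least eight, and every metric on a generic distribution of given corank at least four and large rank. A global version shows that certain noncompact manifolds are determined by the geodesics leaving and re-entering an arbitrarily thin neighbourhood of one torus.
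\end{abstract}
\maketitle

\section*{Introduction}
This paper is about recovering a sub-Riemannian manifold from geodesics that are observed only at their endpoints. Let $M$ be a manifold with boundary, with a distribution $\D$ and a metric $g$ on $\D$. We are given the distances between the points of a small open piece $\Sigma$ of the boundary, transverse to $\D$. Both $\D$ and $g$ are unknown. Our main result, Theorem \ref{main}, is that these distances determine $(\D,g)$ near $\Sigma$ up to isometry, provided the Lie bracket $\Lambda^2\D\to TM/\D$ satisfies two rank conditions. Nothing is assumed about the metric or the shape of $\Sigma$. The competing structure need not be close to the given one, nor satisfy the rank conditions. The geometric reason is that a sub-Riemannian geodesic is not determined by its initial direction, and the extra parameters can be used to bend it back to the boundary.

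Ivey \cite{ivey} showed how to recover a sub-Riemannian metric on a contact three-manifold from its geodesics, given as paths throughout the manifold. Uniqueness for that problem in higher dimensions is studied in \cite{jmz,sz}. For Riemannian metrics, the problem with boundary data is Michel's {\it boundary rigidity problem} \cite{michel}. Its local form was solved in dimension at least three by Stefanov, Uhlmann and Vasy \cite{suv}, near a strictly convex boundary point, and their theorem is the model for ours. On the sub-Riemannian side, the closest published work we know is Flynn's \cite{flynn1,flynn2}, on the linear X-ray transform of functions on the Heisenberg group and on groups of H-type. The pseudodifferential method of \cite{uv,suv} does not apply directly here, because the X-ray transform degenerates at the covectors annihilating $\D$. We keep the exponential weights of \cite{uv}, in the semiclassical form of \cite{vasy}, and replace the parametrix by a compactness argument.

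\section{Turning Geodesics and Boundary Distances}
In this section we state the hypotheses, and convert equality of boundary distances into a conjugacy between geodesic flows. All structures are $C^\infty$.

Let $M$ have dimension $n$, and let $\D$ have rank $m$ and corank $k=n-m$. The Hamiltonian $H(z)=\frac12\bigl|z|_\D\bigr|^2$ on $T^*M$ is {\it quadratic}, meaning that it is a quadratic form on each fibre. It determines $\D$ and $g$. Let $X$ be its Hamiltonian vector field, $\ph_t$ the flow of $X$, and $\pi:T^*M\to M$ the projection. A geodesic is a curve $\pi\ph_t(z)$ with $H(z)>0$, and $\pi_*X(z)\in\D$ is the {\it velocity} of $z$. The canonical one-form $\vartheta$ satisfies
\begin{equation}\label{liou}
\ph_t^*\vartheta=\vartheta+t\,dH .
\end{equation}
An isometry is a diffeomorphism preserving the distribution and the metric. A hypersurface is {\it non-characteristic} where it is transverse to $\D$. We refer to \cite{abb,monty} for background.

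The conditions we impose on $\D$ at a point are these.
\begin{itemize}
\item[(A)] For every nonzero covector $\xi$ annihilating $\D$, the two-form $\xi([v,w])$ on $\D$ has rank at least $8$.
\item[(B)] For every nonzero $v\in\D$, the map $[v,\cdot\,]:\D\to TM/\D$ has rank at least $2$.
\end{itemize}
Both are open conditions, and (A) implies $\D+[\D,\D]=TM$.

\begin{exam}
A distribution is {\it fat} if all the forms in (A) are nondegenerate. Then $[v,\cdot\,]$ is onto, so (A) and (B) hold when $m\ge8$ and $k\ge2$. This includes complex contact structures in complex dimension at least $5$ and quaternionic contact structures in dimension at least $11$.
\end{exam}

\begin{exam}
In $\operatorname{Hom}(\Lambda^2\R^m,\R^k)$, conditions (A) and (B) fail on sets of codimension at least
$$\binom{m-6}2-(k-1)\qquad\text{and}\qquad(m-2)(k-1)-(m-1).$$
For fixed $k\ge4$ and large $m$ both numbers exceed $n$. By transversality, a generic distribution then satisfies (A) and (B) at every point.
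\end{exam}

\begin{defn}
Let $r$ be a function with $dr|_\D\ne0$ at $x_0$. A covector at $x_0$ is {\em turning} if $Xr=0$ and $X^2r<0$ there. A set of turning covectors is {\em full} if it is open in the hyperplane $\{Xr=0\}\subset T^*_{x_0}M$, and every linear function on $\D\cap\ker dr$ vanishes on the velocity of one of its members.
\end{defn}
Turning covectors have nonzero velocity, since $X$ vanishes where $H$ does. By compactness of the space of hyperplanes, every full set contains a relatively compact full subset.

\begin{prop}\label{full}
If {\rm(B)} holds at $x_0$, then for any such $r$ the set of all turning covectors is full.
\end{prop}
\begin{proof}
Let $\nabla r\in\D$ be the horizontal gradient, so that $Xr(z)=z(\nabla r)$. Let $z$ have velocity $v\in\D\cap\ker dr$. Adding to $z$ a covector $\xi$ that annihilates $\D$ keeps the velocity, and changes $X^2r$ by $\xi([v,\nabla r])$. So $v$ is the velocity of a turning covector whenever $[v,\nabla r]\notin\D$. By (B), the other $v$ form a subspace of codimension at least two in $\D\cap\ker dr$, which contains no hyperplane.
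\end{proof}

\begin{defn}
Let $r(x_0)=0$, and let $H'$ be a quadratic function equal to $H$ over $\{r\le0\}$. A {\em conjugacy along} a set $\T$ of turning covectors is a smooth map $\Phi$, from a neighbourhood of $\T$ in $T^*M$ to $T^*M$, such that
$$\Phi^*\vartheta=\vartheta,\qquad H'\circ\Phi=H,\qquad \Phi=\operatorname{id}\ \text{over }\{r\le0\}.$$
\end{defn}
Such a map carries $X$ to the Hamiltonian vector field of $H'$.

Now let $M,M'$ be compact sub-Riemannian manifolds with boundary. Their distances $d,d'$ are the infima of lengths of horizontal curves in $M$ and $M'$. A finite infimum is attained, by compactness. Suppose an open set $\Sigma\subset\di M$ is identified with an open subset of $\di M'$, and is non-characteristic for both structures at $x_0$. Extend both structures slightly across $\Sigma$. The geodesics conormal to $\Sigma$ give coordinates $(r,y)$ near $x_0$ on each manifold, with $r>0$ inside, in which
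$$H=\tfrac12\bigl(\eta_r^2+\Gamma(r,y,\eta)\bigr),\qquad H'=\tfrac12\bigl(\eta_r^2+\Gamma'(r,y,\eta)\bigr).$$
We identify the two neighbourhoods by these coordinates. The next result has Riemannian counterparts in \cite{michel,lsu}; for scattering and conjugacy of general Hamiltonian flows, compare \cite{es}.

\begin{prop}\label{jets}
Suppose $d=d'$ on $\Sigma\times\Sigma$, and $H$ has a turning covector at $x_0$. Then $H'-H$ vanishes to infinite order over $\Sigma$ near $x_0$. If $H'$ is extended by $H$ over $\{r\le0\}$, there is a conjugacy along every compact set of turning covectors at $x_0$.
\end{prop}
\begin{proof}
By the method of characteristics, each unit covector is the differential at its base point of a local solution $S$ of $H(dS)=\frac12$. The domain has uniform size when the covector ranges over a compact set. On a smaller neighbourhood $|S(b)-S(a)|\le d(a,b)$, and the gradient lines of $S$ are the unique minimizers between their endpoints.

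Apply this inequality, with $d=d'$, along $\D'$-horizontal curves in $\Sigma$. It shows that $\Gamma\le1$ implies $\Gamma'\le1$ at $r=0$. By symmetry, $H=H'$ over $\Sigma$.

Let $z_0$ be a unit turning covector. Let $z$ be a nearby unit covector at $a\in\Sigma$ with $\eta_r=\sigma>0$. Its geodesic $\gamma$ runs through $\{0<r\le C\sigma^2\}$ and returns transversally to $\Sigma$, at a point $b$, after a time $\ell\asymp\sigma$. Call this a {\it short arc}. We claim that
\begin{equation}\label{match}
\ph'_\ell(z)=\ph_\ell(z).
\end{equation}

Take $S$ with $dS(a)=z$, so that $S(b)-S(a)=\ell=d(a,b)$. Let $\gamma'$ be a unit speed minimizer from $a$ to $b$ in $M'$. If it met the boundary at an intermediate point $c$, then $c\in\Sigma$ and $d(a,c)+d(c,b)=\ell$. This would put $c$ on $\gamma$, which is impossible.

Solve $H'(dS^\pm)=\frac12$ near $a$ and $b$ respectively, with $S^\pm=S$ on $\Sigma$, $dS^+(a)=dS(a)$ and $dS^-(b)=dS(b)$. A horizontal curve in $M'$, from $a'$ near $a$ to $b'$ near $b$, can be prolonged to $\Sigma$ at its two ends by gradient lines of $S^+$ and $S^-$. The prolonged curve has length at least the increment of $S$ between its ends, because $d'=d$. Hence the original curve satisfies
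$$\text{length}\ \ge\ S^-(b')-S^+(a').$$
For small $t>0$ we also have $S^+(\gamma'(t))\le S(a)+t$ and $S^-(\gamma'(\ell-t))\ge S(b)-t$. So all three inequalities are equalities for $\gamma'|_{[t,\ell-t]}$. This interior arc therefore minimizes $\text{length}+S^+(a')-S^-(b')$ with free endpoints. By the Pontryagin maximum principle it has an extremal lift, whose end values are the same nonnegative multiple of $dS^+$ and $dS^-$. The multiple is the cost multiplier, and nontriviality of the multipliers forces it to be positive. So the $H'$-flow carries $dS^+(\gamma'(t))$ to $dS^-(\gamma'(\ell-t))$ in time $\ell-2t$. Letting $t\to0$ proves \eqref{match}.

Suppose inductively that $H'-H=r^jF(y,\eta)+O(r^{j+1})$, where $j\ge1$. Along a short arc, Gronwall's inequality gives $\ph_t'z-\ph_tz=O(\sigma^{2j-1})$. The $\eta_r$-component of \eqref{match} then reads
$$0=-jF(z)\int_0^\ell r(\gamma(t))^{j-1}dt+O(\sigma^{2j}).$$
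The integral is comparable to $\sigma^{2j-1}$. Letting $\sigma\to0$, we see that $F$ vanishes on a fixed neighbourhood of $z_0$ in $\{r=0,\ \eta_r=0,\ \Gamma=1\}$. Since $F$ is quadratic, it vanishes for $y$ in a fixed neighbourhood of $x_0$. This proves the first assertion.

Finally, fix a small $t_0>0$ and put $\Phi=\ph'_{t_0}\ph_{-t_0}$ near the given compact set. The covector $\ph_{-t_0}z$ lies over $\{r<0\}$, so $H'\circ\Phi=H$. Then $\Phi^*\vartheta=\vartheta$ by \eqref{liou}. If $z$ lies over $\{r\le0\}$, the geodesic from $\ph_{-t_0}z$ to $z$ stays in $\{r\le0\}$ apart from at most one complete short arc. So $\Phi(z)=z$ by \eqref{match} and homogeneity.
\end{proof}

\begin{cor}\label{analytic}
If the data of Proposition \ref{jets} are real-analytic, the two structures are isometric near $x_0$. This applies at every non-characteristic boundary point of a contact manifold.
\end{cor}
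\begin{proof}
The normal coordinates are analytic. In the contact case $[\D,\nabla r]\not\subset\D$, so the proof of Proposition \ref{full} supplies a turning covector.
\end{proof}

The work that follows is needed because smooth structures are not determined by their Taylor series.

\section{A Weighted Estimate for the Transport Equation}
The linearized equation for a conjugacy is $Xu=f$, with $f$ quadratic. Functions $u$ that are linear on the fibres correspond to changes of coordinates. In this section we bound $u$, modulo such functions, in terms of $Xu-f$.

Assume (A) at $x_0$, and take coordinates with $x_0=0$. Let $\rho$ satisfy $\rho(0)=0$ and $H(d\rho)=\frac12$. Choose a frame $Y_1,\dots,Y_n$ such that $Y_1,\dots,Y_m$ is an orthonormal frame of $\D$, $Y_m\rho=1$, and $Y_j\rho=0$ for $j\ne m$. In the fibre coordinates $p_j=z(Y_j)$,
$$X=\sum_{j\le m}p_jY_j+\sum_{j\le n}Q_j(x,p)\,\di_{p_j},\qquad X\rho=p_m,$$
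with each $Q_j$ quadratic. Write $p'=(p_j)_{j\ne m}$ and $q(p')=Q_m(0,p',0)$. Fix a bounded full set $P\subset\R^{n-1}$ with $q<0$ on $\overline P$, a neighbourhood $\Omega$ of $\overline P$ in $T^*M$, and a ball $P_0\subset P$.

Let $h=\e^2$ be a small parameter. Put
$$p_m=\e s,\qquad v=(p_1,\dots,p_{m-1},s),\qquad O=P_0\times(-1,1),$$
and let $V_j=\e Y_j$ for $j<m$ and $V_m=\e^2Y_m$. If $Xu=f+e$, then $\ut=e^{-\rho/h}u$ satisfies
\begin{equation}\label{scaled}
\Bigl(\sum_{j\le m}v_jV_j+Q_m\di_s+s+\e\sum_{j\ne m}Q_j\di_{p_j}\Bigr)\ut=\ft+\widetilde e,
\end{equation}
where $\ft,\widetilde e$ are $f,e$ multiplied by $\e e^{-\rho/h}$. Let $\Pi$ be the orthogonal projection of $L^2(O)$ onto the linear functions of $(p',s)$.

Throughout this section $u$ and $f$ are real and smooth on $\Omega$, $f$ is quadratic, and both vanish for $|x|\ge\delta$, where $\delta$ is small. We set
$$E=\sup_\Omega\, e^{-\rho/h}|Xu-f| .$$
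Choose functions in $C_c^\infty(O)$ dual to the quadratic monomials in $(p',s)$, and integrate \eqref{scaled} against them. The coefficients of $\ft$ then take the form
\begin{equation}\label{coeff}
\ft_\alpha=\sum_jV_jI_{\alpha j}+\sum_\beta b_{\alpha\beta}(x,\e)I_\beta+O(E).
\end{equation}
Here the $b_{\alpha\beta}$ are bounded, and each $I_{\alpha j}(x)$ or $I_\beta(x)$ is a {\it moment} $\int\ut\,\phi\,dp'ds$, with $\phi$ in a fixed finite subset of $C_c^\infty(O)$. Let $I$ be the vector of all these moments.

We first show that $I$ controls $u$. This needs a smoothing property of averages over geodesics. For $0<\lambda\le\theta$, put $W_j=\lambda Y_j$ for $j<m$ and $W_m=\lambda\theta Y_m$, and define
$$(TG)(x)=\int a(x,p',\sigma,t)\,G\bigl(\pi\ph_{\lambda t}(x,p',\theta\sigma)\bigr)\,dp'\,d\sigma\,dt .$$
The amplitude $a$ is supported in a fixed compact set on which $x$ is near $0$ and $t\ne0$.

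\begin{prop}\label{smooth}
There are $C,N$ such that, for all sufficiently small $\theta$ and all words $W^\alpha,W^\beta$ of total length at most three,
$$\|W^\alpha TW^\beta\|_{L^2\to L^2}\le C\|a\|_{C^N}.$$
\end{prop}
\begin{proof}
Around a point $y$ use the coordinates $(b,c)\in\R^m\times\R^k$ given by
$$\Psi_y(b,c)=\exp\Bigl(\lambda\sum_{j<m}b_jY_j+\lambda^2\sum_{j\le k}c_jY_{m+j}\Bigr)\exp(\lambda\theta b_mY_m)\,y .$$
For bounded $(b,c)$, the map $y\mapsto\Psi_y(b,c)$ has Jacobian near one. It therefore suffices to prove the estimate on bounded sets in these coordinates, uniformly in $y$, and integrate its square over $y$.

Let $\omega:\Lambda^2\R^{m-1}\to\R^k$ be the bracket of $Y_1,\dots,Y_{m-1}$ modulo $\D$ at $y$. Regard it as a form on $\R^m$ that ignores the last coordinate. We have $\rho\circ\Psi_y=\rho(y)+\lambda\theta b_m$, so $W_j$ has no $\di_{b_m}$-component for $j<m$. Taylor expansion gives
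$$W_j=\di_{b_j}+\tfrac12\omega(b,e_j)\cdot\di_c+O(\theta),\qquad j\le m,$$
with errors measured in $C^\infty$ on bounded sets. The rescaled geodesic equations are
$$\dot x=\sum_{j<m}p_jW_j+\sigma W_m,\qquad \dot p'=O(\theta),\qquad\dot\sigma=(\lambda/\theta)Q_m .$$
Up to $O(\theta)$ in $C^\infty$, the geodesic starting at $(b,c)$ is therefore at time $t$ at the point $(\bar b,\,c+\frac12\omega(b,\bar b))$, where
$$\bar b_j=b_j+tp_j\quad(j<m),\qquad \bar b_m=b_m+t\sigma+\frac{\lambda t^2}{2\theta}Q_m(y,p',0).$$
Fix $t$ and $p_{m+1},\dots,p_n$, and take the exact $\bar b$ as variable of integration. Then $T$ is an average of operators
$$T_0G(b,c)=\int a_0(b,c,\bar b)\,G\bigl(\bar b,c+S(b,c,\bar b)\bigr)\,d\bar b,\qquad S=\tfrac12\omega(b,\bar b)+O(\theta).$$
By differentiation and integration by parts, a derivative on either side of $T_0$ can be replaced by $c$-derivatives on the right, at the cost of changing the amplitude. A $c$-derivative on the right can also be moved to the left, since $1+\di_cS$ is invertible. We are left to bound $T_0\di_c^\beta$ for $|\beta|\le3$.

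Let $\Delta_\mu$, $\mu=1,2,4,\dots$, be a Littlewood--Paley decomposition in $c$. For $\mu>1$, $T_0\Delta_\mu G$ is $\mu^k$ times an oscillatory integral operator applied to $\widehat G(\bar b,\mu\zeta)$. Its phase is $\mu\,\zeta\cdot(c+S)$, with $|\zeta|\asymp1$. Restriction to a hyperplane lowers the rank of a two-form by at most two, so $\zeta\cdot\omega$ has rank at least $6$ by (A). Hence the mixed Hessian of $\zeta\cdot(c+S)$, in the variables $(b,c)$ and $(\bar b,\zeta)$, has rank at least $k+6$.

H\"ormander's theorem \cite[IX.1.1]{stein} bounds an oscillatory integral operator on $L^2(\R^l)$, with compactly supported amplitude and nonsingular mixed Hessian, by $C\mu^{-l/2}$. Apply it with $l=k+6$, after a finite partition of unity and with the remaining variables frozen. This gives
$$\|T_0\Delta_\mu\|\le C\mu^{k}\mu^{-(k+6)/2}\mu^{-k/2}=C\mu^{-3}.$$
Moving one further $c$-derivative across $T_0$, in either direction, yields
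$$\|\Delta_{\mu'}T_0\di_c^\beta\Delta_\mu\|\le C\min(\mu/\mu',\mu'/\mu).$$
Schur's test finishes the proof.
\end{proof}

Since $Xp_m<0$ near $\overline P$, the flow is transverse to $\{p_m=0\}$ there. Each nearby geodesic has a {\it vertex}, where $p_m=0$ and $\rho$ takes its maximum $\rho^*$. We have
$$\rho^*-\rho=\varkappa\,p_m^2,\qquad \varkappa>0\text{ smooth},\qquad\varkappa(0,p',0)=\frac1{2|q(p')|}.$$
Fix a small $t_0$. Then fix a cutoff $\chi\ge0$ on $\{p_m=0\}$, equal to one near $\overline P$ and supported in a neighbourhood of $\overline P$ much smaller than $t_0$. Consider the segments $|t|\le t_0$ with vertex in the support of $\chi$, and extend $\chi$ to be constant along them and zero elsewhere. These segments lie in $\Omega$. For small $\delta$ their ends lie over $\{|x|>2\delta\}$. Put
$$\|\ut\|_*^2=\int\chi\,e^{-2\varkappa s^2}\,\ut^{\,2}\,dx\,dp'\,ds,$$
where $dx\,dp$ is Liouville measure.

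\begin{prop}\label{control}
There are $C,N$ such that $\|\ut\|_*\le C\|I\|_{L^2}+Ch^{-N}E$ for all small $h$ and $\delta$.
\end{prop}
\begin{proof}
Move the $O(E)$ terms in \eqref{coeff} from $f$ into the error $e$. This costs a power of $h$. For functions on one segment put
$$\beta(F,G)=-\tfrac12\iint|t-t'|F(t)G(t')\,dt\,dt'.$$
The function $u$ vanishes near both ends. Integration by parts gives $\beta(\dot u,\dot u)=\int u^2$ and $|\beta(\dot u,e)|\le C\|u\|_{L^2}\|e\|_{L^1}$. Since $f=\dot u-e$,
$$\int u^2\,dt\le2\beta(f,f)+C\|e\|_{L^1}^2 .$$
Multiply by $\e^{-1}\chi e^{-2\rho^*/h}$ and integrate over all segments, using the invariance of Liouville measure. As $\rho\le\rho^*$, the last term contributes at most $Ch^{-2N}E^2$. The other term is a finite sum of expressions
\begin{equation}\label{form}
\e^{-3}\int|t|\,w(z,t)\,\ft_\alpha(\pi z)\,\ft_{\alpha'}(\pi\ph_tz)\,dx\,dp'\,dp_m\,dt .
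\end{equation}
Here $w$ is a smooth cutoff, times monomials in $(p',s)$ at $z$ and $\ph_tz$, times the values of $e^{-\varkappa s^2}$ at $z$ and $\ph_tz$. Because $Xp_m<0$, we have $p_m(z)^2+p_m(\ph_tz)^2\ge c\,(p_m(z)^2+t^2)$.

Split \eqref{form} smoothly into pieces on which
$$\e+|p_m|+|t|\asymp\theta=2^l\e,\qquad |t|\asymp\lambda=2^{-j}\theta,\qquad l,j\ge0 .$$
Only $\theta\le Ct_0$ occurs, so Proposition \ref{smooth} applies. Each piece equals
$$2^l(\lambda/\e)^2\langle\ft_\alpha,T_\lambda\ft_{\alpha'}\rangle,$$
with $T_\lambda$ an operator of the kind considered there. Thanks to the Gaussian factors, each $C^N$ norm of its amplitude decays faster than any power of $2^{-l}$, uniformly in $j$.

Insert \eqref{coeff}, and note that $V_i=(\e/\lambda)W_i$ for $i<m$ and $V_m=2^{-l}(\e/\lambda)W_m$. Terms with fewer than two vector fields retain a factor $\lambda/\e=2^{l-j}$, and are summable. The others are quadratic expressions in $I$ given by operators $S_\lambda=W_i^*T_\lambda W_{i'}$.

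Fix $l$. For $\lambda'\le\lambda$, the fields $W$ at scale $\lambda'$ are $\lambda'/\lambda$ times those at scale $\lambda$. Proposition \ref{smooth}, with three derivatives on $T_\lambda$ and one on $T_{\lambda'}$, therefore gives
$$\|S_\lambda^*S_{\lambda'}\|+\|S_\lambda S_{\lambda'}^*\|\le C\,2^{-4l}\lambda'/\lambda .$$
By the Cotlar--Stein lemma \cite[VII.2]{stein}, the sum over $\lambda$ has norm at most $C2^{-2l}$. Summing over $l$ bounds \eqref{form} by $C\|I\|^2$.
\end{proof}

Next we solve the equation that will appear in the limit $h\to0$. Let
$$\LL=L^2\bigl(P\times\R,\ e^{-s^2/|q(p')|}dp'ds\bigr).$$
Let $\HH$ be a Hilbert space with a strongly continuous family of unitary operators $e^{b\cdot A}$, $b\in\R^m$, satisfying the Weyl relations
\begin{equation}\label{weyl}
e^{b\cdot A}e^{b'\cdot A}=e^{i\zeta(b,b')/2}e^{(b+b')\cdot A}.
\end{equation}
Here $\zeta$ is a real two-form with $\zeta(e_m,\cdot)=0$. Let $\HH^{-j}$ be the dual of the space of $C^j$ vectors. Smooth compactly supported functions of commuting generators act on every $\HH^{-j}$, by the Fourier inversion formula.

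\begin{prop}\label{model}
Let $\kappa\ge0$, and if $\kappa=0$ assume that $\zeta$ has rank at least $6$. Suppose $w\in\LL\otimes\HH$ satisfies
\begin{equation}\label{limit}
\bigl(v\cdot A+\kappa(q\di_s+s)\bigr)w=F
\end{equation}
as a distribution on $P\times\R$, where $F$ is a quadratic form in $(p',s)$ with coefficients in $\HH^{-1}$. Then $w$ is linear on $O$.
\end{prop}
\begin{proof}
We may assume $\HH$ is separable.

Suppose first that $\kappa>0$. As $A_m$ is central, we may restrict to a subspace on which it is bounded. Put $Z=\kappa+A_m$ and $B=\sum_{j<m}p_jA_j$. Write $F=F_0+sF_1+s^2F_2$, and set
$$\alpha=Z^{-1}F_2,\qquad\beta=Z^{-1}(F_1-B\alpha).$$
Then $\alpha s+\beta$ is linear in $(p',s)$, and $w_1=w-\alpha s-\beta$ satisfies
$$(\kappa q\di_s+Zs+B)w_1=G(p').$$
Fix $p'$ outside a null set, and apply a compactly supported function of $B$. Now $B$ is bounded, and \eqref{limit} shows that $F_j,\alpha,\beta,G$ lie in $\HH$. The operator $R(s)=\exp\bigl((\frac12Zs^2+Bs)/\kappa q\bigr)$ is $e^{-s^2/2|q|}$ times a unitary. So $Rw_1\in L^2(\R;\HH)$, and $\kappa q\,\di_s(Rw_1)=RG$. It follows that $\int RG\,ds=0$. But
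$$\int R\,ds=(2\pi\kappa|q|/Z)^{1/2}\exp\bigl(B^2/(2\kappa|q|Z)\bigr)$$
is invertible. Hence $G=0$, and $Rw_1$ is constant, thus zero. Removing the cutoffs gives $w=\alpha s+\beta$.

Now suppose $\kappa=0$. Write $p=(p',s)\in\R^n$ and $A(p)=v\cdot A$, and pull $\zeta$ back to $\R^n$ by $p\mapsto v$. The equation is $A(p)w(p)=F(p)$ almost everywhere.

Consider the manifold of triples $(p,a,b)$, with $p\in O$, that are mutually $\zeta$-orthogonal and independent modulo $\ker\zeta$. The shifts $p\mapsto p+ta+t'b$ preserve this manifold, and its projections to $p$ and to the manifold of orthogonal pairs $(p,a)$ are submersions. By Fubini's theorem we may therefore discard null sets in what follows.

For almost every triple, $w$ is locally square integrable and satisfies the equation on the part of the plane $p+ta+t'b$ in $O$. The operators $A(p),A(a),A(b)$ commute. At a point $i(\mu_0,\mu_1,\mu_2)$ of their joint spectrum, the equation says that $(\mu_0+t\mu_1+t'\mu_2)w$ is a polynomial of degree two in $(t,t')$. If $|\mu_0|<c|\mu_2|$, with $c>0$ depending on the triple, the first factor vanishes on a line meeting the domain. It then divides the polynomial, since $w$ is locally $L^2$, and so $w$ is affine. Thus, for a test function $\phi$, the vector
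$$G=\int w(p+ta)\,\phi''(t)\,dt$$
has no joint spectrum in $\{|\mu_0|<c|\mu_2|\}$.

Let $G_K$ be the part of $G$ with $|\mu_0|\le K$. For almost every pair $(p,a)$, this vector has bounded $A(b)$-spectrum for almost every $b$ orthogonal to $p$ and $a$. On the space of such $b$ the form $\zeta$ has rank at least $2$. Choose two of them with $\zeta(b,b')\ne0$. The function $t\mapsto\langle e^{tA(b')}G_K,G_K\rangle$ is entire. It vanishes for large real $t$, because $e^{tA(b')}$ translates the spectrum of $A(b)$. Hence $G_K=0$ for all $K$, and $G=0$.

We have shown that, off $\ker\zeta$, the distributional Hessian $J$ of $w$ vanishes on the hyperplane $\ker\varpi$, where $\varpi=\zeta(p,\cdot)$. So $J=\varpi\otimes\alpha+\alpha\otimes\varpi$ for some $\alpha$. For $a,b\in\ker\varpi$, the symmetry $(\di_bJ)(a,a)=(\di_aJ)(b,a)$ reads
$$3\zeta(b,a)\,\alpha(a)=0.$$
As $\zeta\ne0$ on $\ker\varpi$, the form $\alpha$ vanishes there, and $J=\beta\,\varpi\otimes\varpi$. Now $(\di_bJ)(a,\cdot)=\beta\,\zeta(b,a)\,\varpi$ must be symmetric in $a,b\in\ker\varpi$, so $\beta=0$. The set $O\setminus\ker\zeta$ is connected and has full measure, so $w$ is affine on $O$. Its constant term is killed by every $A_j$, since $F$ is homogeneous. That term is zero by \eqref{weyl}.
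\end{proof}

Reducing an estimate to representations of a model group is a familiar device in subelliptic theory; see \cite{hn}. The version we need is carried out in the next proof.

\begin{thm}\label{carleman}
There are $\delta,h_0,C,N>0$ such that, for $u,f$ as above and $0<h<h_0$,
$$\|\ut-\Pi\ut\|_{L^2(\R^n\times O)}\le Ch^{-N}\sup_\Omega\,e^{-\rho/h}|Xu-f| .$$
\end{thm}
\begin{proof}
The field $X$ maps linear functions to quadratic ones. So we may assume $\Pi\ut=0$ without changing $E$. By Proposition \ref{control} it suffices to prove $\|I\|\le Ch^{-N}E$, with the same $N$. If this fails, there is a sequence with
$$\delta\to0,\qquad h\to0,\qquad\|I\|=1,\qquad h^{-N}E\to0,\qquad\|\ut\|_*\le C.$$
We suppress its index. Cut $\ut$ off at $|s|=s_0$, with $s_0\to\infty$ slowly. Then $\ut$ is bounded in $L^2(\R^n)\otimes\LL$.

Write $\ut[\phi]=\int\ut\phi\,dp'ds$. Call $\psi\in C_c^\infty(P\times\R)$ {\it admissible} if it annihilates all quadratic forms, and fix a countable dense set of admissible functions. For each of them, \eqref{scaled} gives
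\begin{equation}\label{weak}
\sum_jV_j\,\ut[v_j\psi]+\ut[s\psi-q\di_s\psi]\to0\quad\text{in }L^2(\R^n).
\end{equation}

{\it Step 1: localization.} Give the $Y_j$ compactly supported coefficients, leaving them unchanged near $0$. Take a partition of unity $\sum\beta(\xi)^2=1$ with bounded overlap. Each $\beta$ has a centre $\xi_*$, support of diameter $O(\tau^{3/5})$ and gradient $O(\tau^{-3/5})$, where $\tau=|\xi_*|+1/h$. For each $\beta$ take a similar partition $\sum\alpha(x)^2=1$, with centres $x_*$, supports of diameter $O(\tau^{-2/5})$ and gradients $O(\tau^{2/5})$. The operators $\Lambda=\alpha(x)\beta(D)$ satisfy $\sum\|\Lambda G\|^2=\|G\|^2$.

For $Y_j=y_j(x)\cdot\di$, let
$$L_j=y_j(x_*)\cdot\di+i\,\xi_*\cdot dy_j(x_*)(x-x_*).$$
These operators are skew-adjoint, and $[L_j,L_l]=i\,\xi_*([Y_j,Y_l](x_*))$. We claim that
\begin{gather}
\sum_\Lambda\tau^{-4/5}\|(\Lambda Y_j-L_j\Lambda)G\|^2\le C\|G\|^2,\label{loc1}\\
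\sum_\Lambda\tau^{-6/5}\|(L_j-i\,\xi_*\cdot y_j(x_*))\Lambda G\|^2\le C\|G\|^2.\label{loc2}
\end{gather}
On the Fourier side, $[\beta(D),Y_j]$ has kernel a constant times $(\beta(\xi)-\beta(\xi'))\,\widehat y_j(\xi-\xi')\cdot\xi'$. Moreover
$$\sum_\beta\tau^{-4/5}|\beta(\xi)-\beta(\xi')|^2|\xi'|^2\le C(1+|\xi-\xi'|)^4.$$
So Young's inequality handles this commutator in \eqref{loc1}. The commutator with $\alpha$ is $O(\tau^{2/5})$ pointwise. Finally
$$Y_j-L_j=O(|x-x_*|)\cdot(\di-i\xi_*)+O(\tau|x-x_*|^2),$$
and $\di-i\xi_*$ costs $O(\tau^{3/5})$ in the square sum over $\alpha$. This proves \eqref{loc1}, and the same bounds prove \eqref{loc2}.

Put $\kappa=(h\tau)^{-1/2}\le1$, $A_j=\tau^{-1/2}L_j$ for $j<m$, and $A_m=\e\tau^{-1/2}L_m$. Apply $\kappa\Lambda$ to \eqref{weak}. By \eqref{loc1} and $\tau\ge1/h$, the functions
$$R_{\Lambda,\psi}=\sum_jA_j\Lambda\ut[v_j\psi]+\kappa\,\Lambda\ut[s\psi-q\di_s\psi]$$
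satisfy $\sum_\Lambda\|R_{\Lambda,\psi}\|^2\to0$. Also $\sum_\Lambda\bigl\||x|\Lambda I\bigr\|^2\le C(\delta^2+h^{6/5})$. So the $\Lambda$ with $x_*$ in a suitable shrinking neighbourhood of $0$ carry at least half of $\sum\|\Lambda I\|^2=1$.

Let $K\to\infty$ slowly, and let $\psi$ run over the first $K$ members of our dense set. The sum over $\Lambda$ of
$$\|\Lambda\ut\|^2+K\sum_\psi\|R_{\Lambda,\psi}\|^2+\tau^{-6/5}\sum_j\|(L_j-i\,\xi_*\cdot y_j(x_*))\Lambda I\|^2$$
stays bounded. Hence we can choose $\Lambda$, with $x_*\to0$ and $\Lambda I\ne0$, for which this quantity is at most $C\|\Lambda I\|^2$.

Put $w=\Lambda\ut/\|\Lambda I\|$, and from now on let $I$ denote the moments of $w$. Then $w$ is bounded in $L^2(\R^n)\otimes\LL$, $\Pi w=0$, $\|I\|=1$, and
\begin{gather}
\sum_jA_jw[v_j\psi]+\kappa\,w[s\psi-q\di_s\psi]\to0,\label{weak2}\\
\|(L_j-i\,\xi_*\cdot y_j(x_*))I\|\le C\tau^{3/5}.\label{centre}
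\end{gather}

{\it Step 2: the moments do not escape to high frequency.} Let $\B:L^2(\R^n)\to L^2(\R^{2n})$ be the isometry
$$\B G(y,\eta)=c_n\tau^{n/4}\int G(x)\,e^{-i\eta\cdot x-\tau|x-y|^2/2}\,dx .$$
The symbol $ia_j$ of $A_j$ is affine, with $\di_xa_j=O(\tau^{1/2})$ and $\di_\xi a_j=O(\tau^{-1/2})$. Hence $\B A_j-ia_j\B$ is uniformly bounded.

Let $w[\phi]$ be a component of $I$. It equals $w[\phi_1]$, where $\phi_1=\phi-\Pi\phi$ on $O$ and $\phi_1=0$ elsewhere. For each unit vector $b\in\R^m$, we claim that $\phi_1$ lies in the closure in $\LL^*$ of the functions $(b\cdot v)\psi$, $\psi$ admissible. Indeed, if $G\in\LL$ is annihilated by all of these, then $(b\cdot v)G$ is a quadratic form. The hyperplane $b\cdot v=0$ meets $P\times\R$: if $b_m\ne0$ solve for $s$, and otherwise use that $P$ is full. So $b\cdot v$ divides the form, $G$ is linear, and $\phi_1$ annihilates $G$.

Given $\nu>0$, by compactness of the sphere there are finitely many $\psi$ in our dense set such that, for each $b$, one of them has $\|\phi_1-(b\cdot v)\psi\|_{\LL^*}<\nu$. Take $b=a/|a|$ at each point of $\R^{2n}$. Then
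$$|\B w[\phi]|\le\nu\|\B w\|_\LL+|a|^{-1}\sum_\psi\Bigl|\sum_ja_j\B w[v_j\psi]\Bigr| .$$
The last sum is bounded in $L^2$, by \eqref{weak2}. So for large $R$, the function $I_R=\B^*1_{\{|a|\le R\}}\B I$ satisfies
\begin{equation}\label{tight}
\limsup\|I-I_R\|\le C\nu,\qquad\|A_jI_R\|\le C+R .
\end{equation}

Pass to a subsequence along which $\kappa$ and $\xi_*/\tau$ converge. Keep the name $\kappa$ for the first limit, and call the second $\xi$. The scalars $[A_j,A_l]$ tend to $i\zeta_{jl}$, where $\zeta_{jl}=\xi([Y_j,Y_l](0))$ for $j,l<m$, and $\zeta_{jm}=0$.

Suppose $\kappa=0$, so that $|\xi|=1$. Pair $A_jI$ with $I_R$ for a fixed small $\nu$, and use \eqref{centre} and \eqref{tight}. This gives
$$\tau^{-1}|\xi_*\cdot y_j(x_*)|\le C\bigl((h\tau)^{-1/2}+\tau^{-2/5}\bigr)\to0\qquad(j\le m).$$
Thus $\xi$ annihilates $\D$, and $\zeta$ has rank at least $6$ by (A).

{\it Step 3: the limit.} Form the Hilbert space of bounded sequences in $L^2(\R^n)$, with inner products taken as limits along a nonprincipal ultrafilter, modulo null sequences. Let $\HH$ be the closed subspace of sequences $G$ with
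$$\lim_{t\to0}\ \lim\ \sup_{|b|\le t}\|e^{b\cdot A}G-G\|=0 .$$
The operators $e^{b\cdot A}$ preserve $\HH$, are strongly continuous on it, and satisfy \eqref{weyl}. By \eqref{tight}, the components of $I$ belong to $\HH$.

Project the sequence $w[\phi]$ orthogonally to $\HH$, for each $\phi\in\LL^*$. This is a Hilbert--Schmidt map, so it defines $w_\infty\in\LL\otimes\HH$. We have $\Pi w_\infty=0$, and the vector of moments of $w_\infty$ has norm one.

Pair \eqref{weak2} with sequences $\int\phi(b)e^{b\cdot A}G\,db$, where $G\in\HH$ and $\phi\in C_c^\infty(\R^m)$. On these, $A_j$ acts by differentiating $\phi$ and multiplying it by a convergent linear function. The integrals pass to the limit by the equicontinuity that defines $\HH$. Such vectors are dense among the $C^1$ vectors. Hence the left side of \eqref{limit}, for $w_\infty$, is annihilated by every admissible $\psi$, and so is a quadratic form.

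By Proposition \ref{model}, $w_\infty$ is linear on $O$. As $\Pi w_\infty=0$, it vanishes on $O$. Then all its moments vanish, a contradiction.
\end{proof}

\section{Local and Global Rigidity}
Theorem \ref{carleman} loses derivatives and powers of $h$. The error in linearizing a conjugacy is quadratic, and this outweighs both losses. Trading derivatives against a quadratic error by interpolation is known from \cite{cds,su}. Here it is combined with an iteration in $h$.

\begin{prop}\label{ucp}
Suppose $H$ satisfies {\rm(A)} at $x_0$, and $H'$ is a smooth quadratic function equal to $H$ over $\{r\le0\}$. Suppose there is a conjugacy along a full set. Then near $x_0$ there is a diffeomorphism, equal to the identity on $\{r\le0\}$, that carries $H$ to $H'$.
\end{prop}
\begin{proof}
Take coordinates with $x_0=0$, and a relatively compact full subset $P$ of the given set. For small $c>0$, the covectors in $\overline P$ are also turning for $r+c|x|^2$. Let $\rho$ solve $H(d\rho)=\frac12$ and have the same sign as $r+c|x|^2$. We are now in the setting of Section 2, and
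\begin{equation}\label{lens}
\rho\ge c'|x|^2\quad\text{on }\{r\ge0\}.
\end{equation}

Fix $p_0'\in P_0$. The map $x\mapsto\pi\Phi(x,p_0',0)$ is the identity on $\{r\le0\}$, so it is a diffeomorphism near $0$. Pulling $H'$ back by it, we may assume that
\begin{equation}\label{gauge}
\pi\Phi(x,p_0',0)=x .
\end{equation}
We shall show that $f=H'-H$ now vanishes near $0$. Let $\mu(t)$ be the $C^1$ norm of the coefficients of $f$ on $\{\rho\le t\}$, in a fixed small neighbourhood. Since $f=0$ for $\rho\le0$, $\mu$ vanishes to infinite order at $0$. We consider only $t$ so small that $\mu(t)\le1$.

In canonical coordinates write $\Phi(x,\eta)=(x+a,\eta+b)$. The function $\rho$ is strictly concave along geodesics near $\overline P$. So each $z$ in a small neighbourhood $\Omega$ of $\overline P$ is joined to $\{\rho<0\}$ by a short segment on which $\rho\le\rho(z)$. Gronwall's inequality on that segment gives
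$$|a|+|b|+|Xa|\le C\mu(\rho).$$
Put $u=\eta\cdot a$. The identity $\Phi^*\vartheta=\vartheta$ is equivalent to
\begin{equation}\label{du}
du=a\cdot d\eta-b\cdot dx-b\cdot da .
\end{equation}
Hence $Xu=-a\cdot\di_xH-b\cdot\di_\eta H-b\cdot Xa$. Expanding $H'\circ\Phi=H$ by Taylor's formula, we obtain
\begin{equation}\label{quad}
|Xu-f|\le C\mu(\rho)^2 .
\end{equation}

Fix a small $t_1>0$. Multiply $u$ and $f$ by a function of $\rho$ equal to one for $\rho\le t_1$ and zero for $\rho\ge2t_1$. By \eqref{lens}, the products have support small enough for Theorem \ref{carleman}. Define
$$Z(h)=\max\Bigl(e^{-t_1/h},\ \sup_{0\le t\le t_1}e^{-t/h}\mu(t)\Bigr).$$
By \eqref{quad}, the supremum in that theorem is at most $CZ(2h)^2$.

Fix $t\in[0,t_1]$ and put $\Theta=\min(1,e^{t/h}Z(2h)^2)$, so that $\mu(t)^2\le\Theta$. Write $\lesssim$ for an inequality up to a factor $Ch^{-N}$, with $C,N$ independent of $t$ and $h$. Work on $B_t\times O$, where $B_t$ is the part $\{\rho\le t\}$ of a fixed box having $\rho$ as one coordinate. Theorem \ref{carleman} gives
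$$\|u-\Pi u\|_{L^2}\lesssim\Theta .$$
All derivatives of $u$ and $\Pi u$ in $(x,p',s)$ are bounded independently of $h$. For any family $G$ with this property, and any fixed $\nu<1$, interpolation gives $\|G\|_{C^1}\le C\|G\|_{L^2}^\nu$, uniformly in $t$. Thus $\|u-\Pi u\|_{C^1}\lesssim\Theta^\nu$.

Interpolation also gives $|\di_\eta a|\le C\mu(t)^\nu$ at $(p_0',0)$. By \eqref{gauge} and \eqref{du}, the fibre derivative of $u$ there is $O(\mu(t)^{1+\nu})=O(\Theta^\nu)$. This bounds the linear function $\Pi u$, and so $|u|\lesssim\Theta^\nu$. Interpolating again gives $|Xu|\lesssim\Theta^{\nu^2}$. By \eqref{quad} the same bound holds for $f$ on $B_t\times O$, and hence for its coefficients. A last interpolation gives $\mu(t)\lesssim\Theta^{\nu^3}$.

Choose $\nu^3=\frac34$ and take the supremum over $t$. We get $Z(\frac43h)\lesssim Z(2h)^{3/2}$; that is, for all small $h$,
$$Z(\tfrac23h)\le Ch^{-N}Z(h)^{3/2}.$$
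Put $h_j=(\frac23)^jh_0$. Taking logarithms and summing gives
$$h_j\log Z(h_j)\le h_0\log Z(h_0)+C'h_0\log(1/h_0),$$
with $C'$ independent of $j$ and of small $h_0$. But $Z(h)$ tends to zero faster than any power of $h$, because $\mu$ vanishes to infinite order. So for some $h_0$ the right side is a negative number $-t_2$. Then $\mu(t)\le e^{(t-t_2)/h_j}$ for every $j$, and $\mu(t)=0$ for $t<\min(t_1,t_2)$.
\end{proof}

\begin{thm}\label{main}
Let $(M,\D,g)$ and $(M',\D',g')$ be smooth compact sub-Riemannian manifolds with boundary. Let an open set $\Sigma\subset\di M$ be identified by a diffeomorphism with an open subset of $\di M'$. Suppose $x_0\in\Sigma$ is non-characteristic for both structures, and $\D$ satisfies {\rm(A)} and {\rm(B)} at $x_0$. If $d=d'$ on $\Sigma\times\Sigma$, then there is an isometry between neighbourhoods of $x_0$ in $M$ and $M'$ which is the identity on the boundary.
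\end{thm}
\begin{proof}
By Proposition \ref{full} the turning covectors form a full set. Proposition \ref{jets} gives a conjugacy along a relatively compact full subset, and Proposition \ref{ucp} gives the isometry.
\end{proof}

\noindent{\it Remark.}
Some condition like (B) is necessary. On a product $[0,1]\times M_0$, multiply the metric by any function that is at least one and equals one on $\{0\}\times M_0$. Distances between points of $\{0\}\times M_0$ do not change, although (A) holds whenever it holds for $M_0$.

\medskip
For the global result, let $M,M'$ be complete connected sub-Riemannian manifolds without boundary, with bracket-generating distributions. Let $\psi:U\to U'$ be an isometry between nonempty open subsets, with cotangent lift $\psi_*$. We say that $\psi$ {\it preserves lens data} if the following holds for all $z\in T^*U$ and $t\in\R$: the covector $\ph_tz$ lies over $U$ exactly when $\ph'_t\psi_*z$ lies over $U'$, and in that case $\ph'_t\psi_*z=\psi_*\ph_tz$.

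Given a function $\rho$ on $M$, call a turning covector at $x$ {\it escaping} if, in each direction, its geodesic reaches $U$ before returning to the level $\rho(x)$. This is an open condition on turning covectors at $x$.

\begin{thm}\label{global}
Let $K=M\setminus U$, and let $\rho$ be a smooth function on $M$ with $K\cap\{\rho\le c\}$ compact for every $c$. Suppose that at each point of $K$, condition {\rm(A)} holds, $d\rho|_\D\ne0$, and the escaping covectors form a full set. If $\psi$ preserves lens data, it extends to an isometry $M\to M'$.
\end{thm}
\begin{proof}
Let $U_c=U\cup\{\rho<c\}$, which equals $U$ for very negative $c$. Each point of $U_c$ is joined to $U$ by a geodesic in $U_c$. So $\psi$ has at most one extension to $U_c$ as a local isometry. It suffices to show that such an extension, still called $\psi$, continues to $U_{c'}$ for some $c'>c$.

Let $x\in K$ with $\rho(x)=c$. Let $z_0$ be an escaping covector at $x$, reaching $U$ at times $t_-<0<t_+$. Near $z_0$ put
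$$\Phi=\ph'_{-t_-}\psi_*\ph_{t_-}=\ph'_{-t_+}\psi_*\ph_{t_+}.$$
The lens data show that the two expressions agree and do not depend on $t_\pm$. By \eqref{liou}, $\Phi$ preserves the canonical one-form and the Hamiltonian. It equals $\psi_*$ over $U$, by the lens data. It also equals $\psi_*$ over $\{\rho<c\}$, because one half of the geodesic then stays in $\{\rho<c\}$.

Choose a local section $\sigma$ of $T^*M$ through $z_0$, and let $\psi_x=\pi\Phi\sigma$. This smooth map agrees with $\psi$ on $U_c$ near $x$. By continuity, $(d\psi_x)^*\Phi(z)=z$ for all $z\in T_x^*M$ near $z_0$, so $\psi_x$ is a local diffeomorphism. Pull $H'$ back by it and apply Proposition \ref{ucp}, with $r=\rho-c$. We obtain an isometry near $x$ that agrees with $\psi$ on $\{\rho<c\}$. Its lift intertwines the flows, so it equals $\Phi$ near $z_0$. Thus this isometry is $\psi_x$.

Two isometries that agree on one side of a non-characteristic hypersurface agree near it, as one sees by following conormal geodesics. Hence the germs $\psi_x$ fit together on a neighbourhood of the compact set $K\cap\{\rho=c\}$. This gives the continuation, and so a local isometry $\psi:M\to M'$.

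Horizontal paths in $M'$ lift to $M$, by completeness. By the bracket-generating condition, each point of $M'$ is joined to the points of some neighbourhood by a continuous family of horizontal paths. So $\psi$ is a covering. Every point of $K$ lies on a geodesic from $U$, so the lens data give $\psi(K)\cap U'=\emptyset$. The covering therefore has one sheet.
\end{proof}

\begin{exam}
Let $M=\R^m\times\R^k$ be a Carnot group satisfying (A), with horizontal coordinate $b\in\R^m$, and let $K$ be any compact set. Take $\rho=-|b-b_0|^2$, with $b_0$ outside the projection of $K$. The horizontal lines tangent to the level sets are escaping, so Theorem \ref{global} applies.
\end{exam}

\begin{exam}({\it a thin tube})
Take a group of H-type with $m\ge8$ and $k\ge2$. Its bracket is given by $\zeta\cdot[b,b']=\langle J_\zeta b,b'\rangle$, where $J_\zeta^2=-|\zeta|^2$. Let $M$ be its quotient by a lattice in the centre. Let $U=\{|b|<\delta\}$ for any $\delta>0$, and let $\rho=|b|^2$. For $|\zeta|=1$ the circles
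$$b(t)=\tfrac12\bigl(b_0+e^{tJ_\zeta}b_0\bigr)$$
lift to geodesics, along which $\rho=\frac12|b_0|^2(1+\cos t)$. They are escaping. The multiples of their initial velocities fill a $k$-dimensional subspace, so the escaping covectors form a full set. Hence the whole noncompact manifold $M$ is determined, among all complete connected smooth sub-Riemannian manifolds, by the structure and lens data on an arbitrarily thin neighbourhood of the central torus.
\end{exam}

\section{Discussion}
The two hypotheses play different roles. Condition (B) is geometric: it supplies enough geodesics that turn back to the boundary, whatever the shape of the boundary. Condition (A) is analytic, and enters only through Propositions \ref{smooth} and \ref{model}. We do not claim that the number $8$ is optimal, and the argument does not reach distributions of step greater than two.

Nor does it settle the smooth problem on the contact three-manifolds of \cite{ivey}. There Proposition \ref{jets} and Corollary \ref{analytic} recover the Taylor series, and hence any analytic structure, at every non-characteristic point. But $\D\cap T\Sigma$ is a line, so no set of turning covectors is full. Whether smooth structures in dimension three are locally determined by their boundary distances is a question we leave open.

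\end{document}
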